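# A finitely presented group of operators on ℚ[X,Y] containing every GLₙ(ℚ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give ten elementary operators on $\mathbb Q[X,Y]$ and prove that the unit group of the ring they generate is finitely presented. This group contains $\mathrm{GL}_n(\overline{\mathbb Q})$ for every $n$, as well as the lift $\overline T$ of Thompson's group $T$. Its Heisenberg extension is finitely presented and has centre exactly $(\mathbb Q,+)$. We give explicit presentations of both groups. We also obtain an explicit finitely presented simple group containing every $\mathrm{GL}_n(\overline{\mathbb Q})$.

## 1. Introduction

### Previous results

Belk, Hyde and Matucci [BHM] proved that the finitely presented group $\overline T$ has continuum many subgroups isomorphic to $\mathbb Q$, all containing its centre $\mathbb Z$. They also announced an explicit finitely presented simple group $V\mathcal A$ containing all countable abelian groups. Their paper leaves two problems open.

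1. Find an explicit and natural finitely presented group containing $\mathrm{GL}_n(\mathbb Q)$. This is the remaining part of the problem of Bridson and de la Harpe [Ko, Problem 14.10(c)]; see also [BBMZ, Problem 2.7].
2. Find a natural finitely presented group whose centre is $\mathbb Q$, or at least contains $\mathbb Q$.

The best previous results I know of come from general embedding machinery. Mikaelian [Mi] makes Higman's embedding theorem algorithmic and announces, as an application, an explicit overgroup of $\mathrm{GL}_n(\mathbb Q)$. Hurley and Ould Houcine proved that finitely presented groups with centre $\mathbb Q$ exist (see [OH], [BHM]). The recent proof of the Boone–Higman conjecture [OA] implies that $\mathrm{GL}_n(\mathbb Q)$ has a finitely presented simple overgroup, and a companion paper gives one of type $F_\infty$. The construction in [OA] encodes an algorithm for the word problem.

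Thus abstract existence is known. Here we answer both problems with concrete groups of operators, whose definitions involve no encoding of an algorithm.

### New results

Let $M=\mathbb Q[X,Y]$. For $i,j\in\{0,1\}$ define linear operators on $M$ by
$$
s_if=X^if(X^2,Y),\qquad t_i(X^{2m+j}Y^n)=\delta_{ij}X^mY^n,
$$
$$
\sigma_if=Y^if(X,Y^2),\qquad \tau_i(X^mY^{2n+j})=\delta_{ij}X^mY^n .
$$
Let $h$ be the diagonal operator given by the ruler sequence $1,2,1,3,1,2,1,4,\dots$:
$$
h(X^mY^n)=v_2(2m+2)\,X^mY^n,
$$
where $v_2$ is the $2$-adic valuation. Let $A$ be the ring generated **over $\mathbb Z$** by the ten operators $s_i,t_i,\sigma_i,\tau_i,h^{\pm1}$, and put
$$G=A^\times .$$

**Theorem A.** *The group $G$ is finitely presented, and its centre is $\mathbb Q^\times$. Moreover:*

1. *$G$ contains $\mathrm{GL}_\infty(\overline{\mathbb Q})=\bigcup_n\mathrm{GL}_n(\overline{\mathbb Q})$, and hence every countable abelian group.*
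2. *For each $n\ge2$, $G$ has continuum many subgroups that are isomorphic to $\mathrm{GL}_n(\mathbb Q)$ and contain the centre.*
3. *$G$ contains $\overline T$.*

Let $M^\vee$ be the span of the coefficient functionals on $M$. Define a group of operators on $\mathbb Q\oplus M\oplus\mathbb Q$ by
$$
\Gamma=\left\{\begin{pmatrix}1&\xi&q\\0&g&v\\0&0&1\end{pmatrix}: g\in G,\ v\in M,\ \xi\in M^\vee,\ q\in\mathbb Q\right\}.
$$

**Theorem B.** *The group $\Gamma$ is finitely presented, contains $G$, and has centre isomorphic to $(\mathbb Q,+)$.*

**Theorem C.** *The affine group $M\rtimes G$ is finitely presented and acts faithfully and $2$-transitively on $M$. The twisted Brin–Thompson group of this action is a finitely presented simple group containing $\mathrm{GL}_\infty(\overline{\mathbb Q})$.*

Finite presentations of $G$, $M\rtimes G$ and $\Gamma$ are given in Section 6.

### Method and credit

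The starting point is the relation $h=1+s_1ht_1$. It says that $h$ is similar to $\mathrm{diag}(1,h+1)$, so inverting $h$ inverts every positive integer. This makes $A$ a $\mathbb Q$-algebra that is finitely presented as a ring (Section 2). The second variable $Y$ serves to make $K_1(A)$ and $K_2(A)$ vanish (Section 3). We then identify $G$ with a Steinberg group (Sections 4 and 5).

Section 5 adapts to characteristic zero the frame-complex strategy by which Khanh [Kh] proved that the unit group of the Leavitt algebra $L_{\mathbb F_2}(1,2)$ is finitely presented. Lemma 8 is a form of Voronetsky's refinement of Steinberg groups [Vo]. Proposition 6 is a variant of a theorem of Krstić and McCool [KM]. Affine Steinberg groups are combined with Zaremsky's criterion in [OA], as they are in Theorem C. Placing a large centre in the corner of a triangular group goes back to Abels [Ab].

Rings are unital, and $[x,y]=xyx^{-1}y^{-1}$.

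## 2. The ring

Let $R$ be the ring with generators $s_0,s_1,t_0,t_1,h,h^{-1}$ and relations
$$
t_is_j=\delta_{ij},\qquad s_0t_0+s_1t_1=1,\qquad hh^{-1}=h^{-1}h=1,\qquad h=1+s_1ht_1. \tag{1}
$$
Let $L$ be the Leavitt ring, with generators $\sigma_i,\tau_i$ and relations
$$
\tau_i\sigma_j=\delta_{ij},\qquad \sigma_0\tau_0+\sigma_1\tau_1=1. \tag{2}
$$
From now on $A$ denotes $R\otimes_{\mathbb Z}L$. It has ten generators and 37 relations: (1), (2), and the 24 relations saying that Latin generators commute with Greek ones.

The operators of Section 1 satisfy these relations, so $M$ is an $A$-module and $A\neq0$. Lemma 2 shows that $M$ is faithful, so the two meanings of $A$ agree.

There is an anti-involution $*$ of $A$ with $s_i^*=t_i$, $\sigma_i^*=\tau_i$ and $h^*=h$. It gives the adjoint for the bilinear form $\langle\ ,\ \rangle$ on $M$ in which the monomials are orthonormal.

**Lemma 1.** *For every $n\geq0$, both $h+n$ and $n+1$ are invertible in $R$. In particular, $R$ and $A$ are $\mathbb Q$-algebras.*

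*Proof.* From (1),
$$hs_0=s_0,\qquad hs_1=s_1(h+1),\qquad t_0h=t_0,\qquad t_1h=(h+1)t_1.$$
Hence $hs_1^n=s_1^n(h+n)$ and $t_1^nh=(h+n)t_1^n$, so $t_1^nh^{-1}s_1^n$ is a two-sided inverse of $h+n$. Since $(h+n)s_0=(n+1)s_0$, we get
$$
(n+1)\cdot t_0t_1^nh^{-1}s_1^ns_0=1. \tag{3}
$$
∎

Let $B=\mathbb Q[z,(z+n)^{-1}:n\ge0]\subset\mathbb Q(z)$. For $f\in B$ the element $f(h)$ is defined, and
$$
f(h)s_0=f(1)s_0,\quad f(h)s_1=s_1f(h+1),\quad t_0f(h)=f(1)t_0,\quad t_1f(h)=f(h+1)t_1. \tag{4}
$$
For a binary word $v=v_1\cdots v_m$ put $s_v=s_{v_1}\cdots s_{v_m}$ and $t_v=s_v^*$. Define $\sigma_v,\tau_v$ likewise. Then $t_vs_v=1$, and $t_vs_w=0$ if neither word is a prefix of the other. Also $\sum_{|v|=N}s_vt_v=1$. By (4), every element of $A$ is a finite sum of terms
$$
s_vf(h)t_w\,\sigma_{v'}\tau_{w'}\qquad(f\in B). \tag{5}
$$

**Lemma 2.** *For every nonzero $a\in A$ there are $b,c\in A$ with $bac=1$. In particular, $A$ is simple and $M$ is faithful.*

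*Proof.* Write $a$ as a sum of terms (5), and let $N$ bound all the lengths $|w|,|w'|$. Since $\sum_{|u|=|u'|=N}s_u\sigma_{u'}\tau_{u'}t_u=1$, there are words $u,u'$ of length $N$ with $a_1=as_u\sigma_{u'}\ne0$. By (4),
$$a_1=\sum_{v,v'}s_v\sigma_{v'}f_{v,v'}(h),$$
where some $f_{v,v'}\in B$ is nonzero. Choose $n\geq 0$ such that this function does not vanish at $n+1$. Then
$$a_2=a_1s_1^ns_0=\sum_{v,v'}f_{v,v'}(n+1)\,s_{v1^n0}\,\sigma_{v'}.$$
After renaming the words, $a_2=\sum\lambda_{v,v'}s_v\sigma_{v'}$, where the sum is over distinct pairs and the rational coefficients are not all zero.

Let $m$ bound the lengths of these words, and put $w=0^m1$. If $v,\tilde v$ are distinct words of length at most $m$, then neither of $vw,\tilde vw$ is a prefix of the other. This is clear for equal lengths. If $|v|<|\tilde v|$, the two words differ in position $|v|+m+1$. Therefore
$$t_{vw}\tau_{v'w}\,a_2\,s_w\sigma_w=\lambda_{v,v'}.$$
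Choose a nonzero coefficient and divide by it. ∎

Write $\mathbf 1\in M$ for the constant polynomial $1$, and put
$$\mathfrak a=A(s_0-1)+A(\sigma_0-1),\qquad\text{so that}\qquad \mathfrak a^*=(t_0-1)A+(\tau_0-1)A.$$

**Lemma 3.** *The module $M$ is simple. For $a\in A$, we have $a\mathbf 1=0$ if and only if $a\in\mathfrak a$, and $\langle\mathbf 1,a\mathbf 1\rangle=0$ if and only if $a\in\mathfrak a+\mathfrak a^*$.*

*Proof.* We have $s_v\sigma_w\mathbf 1=X^mY^n$, where $v,w$ are binary expansions of $m,n$ with the least significant digit first. Thus $A\mathbf 1=M$. If $|v|=|w|=N$ and $f\in M$ has degree less than $2^N$, then $t_v\tau_wf$ is the coefficient of $X^mY^n$ in $f$. Hence $M$ is simple.

Clearly $\mathfrak a\mathbf 1=0$. Any $a\in A$ is congruent modulo $\mathfrak a$ to $as_0^N\sigma_0^N$. For large $N$ this is a rational linear combination of elements $s_v\sigma_w$, by (4) and (5). Modulo $\mathfrak a$, the element $s_v\sigma_w$ is unchanged by appending zeros to $v$ or $w$, so it depends only on the monomial $s_v\sigma_w\mathbf 1$. It follows that $A/\mathfrak a\to M$ is injective.

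Clearly $\langle\mathbf 1,a\mathbf 1\rangle=0$ for $a\in\mathfrak a+\mathfrak a^*$. Each nonconstant monomial is killed by a power of $t_0$ or of $\tau_0$, so it lies in $(t_0-1)M+(\tau_0-1)M=\mathfrak a^*\mathbf 1$. If $a\mathbf 1$ has zero constant term, we therefore have $a\mathbf 1=b\mathbf 1$ for some $b\in\mathfrak a^*$, and $a-b\in\mathfrak a$. ∎

For $d\ge1$ put $p_i=s_1^{i-1}s_0$ for $1\le i<d$, and $p_d=s_1^{d-1}$. Then $p_i^*p_j=\delta_{ij}$ and $\sum p_ip_i^*=1$. So $A^d\cong A$ as right modules, and we have compatible isomorphisms
$$
\mathrm{Mat}_d(A)\to A,\quad (a_{ij})\mapsto\sum p_ia_{ij}p_j^*,\qquad\quad M^d\to M,\quad (m_i)\mapsto\sum p_im_i. \tag{6}
$$
The second preserves the bilinear forms. In particular,
$$\mathrm{GL}_d(\mathbb Q)\subset\mathrm{GL}_d(A)\cong G,$$
and (3) and (6) are explicit formulas for this embedding.

## 3. Vanishing of K-theory

We use three published results.

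* **Bavula [Ba].** The Jacobian algebra $\mathbb A_1$, that is, the $\mathbb Q$-algebra of operators on $\mathbb Q[X]$ generated by $X$, $\partial=d/dX$ and $(\partial X)^{-1}$, has left and right global dimension $1$.
* **Bergman [Be, §5].** Let $D$ be a right hereditary algebra over a field. The algebra obtained from $D$ by adjoining a universal isomorphism between two nonzero finitely generated projective modules is right hereditary.
* **Waldhausen [Wa, Theorems 2 and 4].** Let $C$ be a regular coherent ring, meaning that every finitely presented module has a finite resolution by finitely generated projectives. For an automorphism $\beta$ of $C$ and $n\geq 1$, the twisted Laurent ring fits into an exact sequence
$$K_n(C)\xrightarrow{1-\beta_*}K_n(C)\to K_n(C_\beta[u^{\pm1}])\to K_{n-1}(C)\xrightarrow{1-\beta_*}K_{n-1}(C).$$

**Lemma 4.** *The ring $R$ is left and right hereditary.*

*Proof.* Let $D$ be the $\mathbb Q$-algebra with generators $x,y,h^{\pm1}$ and relations $yx=1$ and $h=1+xhy$. Put $e=1-xy$. The algebra $D$ acts on $\mathbb Q[X]$: the element $x$ is multiplication by $X$, the element $y$ is the backward shift, and $hX^n=(n+1)X^n$. Since $\partial=hy$ and $h=\partial x$ as operators, the image of $D$ is $\mathbb A_1$.

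We check that the action is faithful. As in Section 2, the elements $h+n$ for $n\geq0$ are invertible, and $D$ is spanned by the elements $x^if(h)y^j$ with $f\in B$. Since $he=e$,
$$f(h)=f(1)e+xf(h+1)y.$$
Grade $D$ by $\deg x=1$, $\deg y=-1$, $\deg h=0$. The kernel of the action is graded. By repeated use of the last identity, an element of degree $d$ can be written, for large $N$, as
$$\sum_{\max(0,-d)\le j<N}\lambda_jx^{j+d}ey^j+x^{N+d}f(h)y^N\qquad(\lambda_j\in\mathbb Q,\ f\in B).$$
It sends $X^j$ to $\lambda_jX^{j+d}$ for $j$ in the indicated range, and sends $X^{N+m}$ to $f(m+1)X^{N+m+d}$ for $m\ge0$. If it acts as zero, then all $\lambda_j$ vanish and $f=0$. Thus $D\cong\mathbb A_1$, and $D$ is hereditary.

By Lemma 1, the relations (1) also present $R$ as a $\mathbb Q$-algebra. Put $s_1=x$ and $t_1=y$. Then $R$ is obtained from $D$ by adjoining $s_0,t_0$ subject to $t_0s_0=1$ and $s_0t_0=e$. Indeed, these give $s_0=es_0$ and $t_0=t_0e$, and hence $t_1s_0=t_0s_1=0$. This is the adjunction of a universal isomorphism $D\cong eD$. So $R$ is right hereditary by Bergman's theorem, and left hereditary by applying $*$. ∎

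**Proposition 5.** *$K_n(A)=0$ for all $n\ge1$.*

*Proof.* We have $A=R\otimes_{\mathbb Q}L_{\mathbb Q}$, where $L_{\mathbb Q}=\mathbb Q\otimes L$. Grade $A$ by $\deg R=0$, $\deg\sigma_i=1$ and $\deg\tau_i=-1$. Its degree-zero part is $C=\bigcup_m C_m$, where
$$C_m=\sum_{|v|=|w|=m}R\,\sigma_v\tau_w\cong\mathrm{Mat}_{2^m}(R).$$
The inclusion $C_m\subset C_{m+1}=C_m\otimes_{\mathbb Q}\mathrm{Mat}_2(\mathbb Q)$ is $c\mapsto c\otimes1$. So $C$ is the tensor product of $C_m$ with a $\mathbb Q$-algebra, and is free over $C_m$ on both sides.

A finitely generated right ideal of $C$ therefore has the form $JC\cong J\otimes_{C_m}C$ for a right ideal $J$ of some $C_m$. It is projective by Lemma 4. The same holds on the left. Hence $C$ is semihereditary, and in particular regular coherent.

By Morita invariance and compatibility of $K$-theory with directed unions,
$$K_n(C)=\varinjlim\bigl(K_n(R)\xrightarrow{2}K_n(R)\xrightarrow{2}\cdots\bigr)=K_n(R)[\tfrac12]\qquad(n\geq0).$$

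The element $u=t_0\sigma_0+t_1\sigma_1$ has degree $1$ and inverse $s_0\tau_0+s_1\tau_1$. Thus $A=\bigoplus_{k\in\mathbb Z}Cu^k$ is a twisted Laurent ring, for the automorphism $\beta(c)=u^{-1}cu$. For $r\in R$,
$$\beta(r)=s_0rt_0+s_1rt_1.$$
Give $R$ the left action through $\beta$ and the usual right action. The map $(a,b)\mapsto s_0a+s_1b$ is an isomorphism from the standard bimodule $R\oplus R$ to this bimodule. By additivity, $\beta|_R$ induces multiplication by $2$ on $K_n(R)$.

Consequently $\beta_*=2$ on $K_n(C)=K_n(R)[\frac12]$. So $1-\beta_*=-1$ is bijective for all $n\ge0$, and Waldhausen's sequence gives the result. ∎

## 4. Finite presentations of Steinberg groups

We use the following identity, valid in any group.

**(∗)** *If $[x,z]=1$, and $[y,z]$ commutes with both $z$ and $[x,y]$, then $[x,[y,z]]=[[x,y],z]$.*

To see this, put $u=[x,y]$ and $v=[y,z]$. Then
$$xvx^{-1}=[uy,z]=uvu^{-1}[u,z]=v[u,z],$$
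and $v$ commutes with $[u,z]$.

Let $\Lambda$ be a ring. The Steinberg group $\mathrm{St}_n(\Lambda)$ has generators $x_{ij}(a)$, for $a\in\Lambda$ and $1\le i\ne j\le n$, and relations

* **(S1)** $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$;
* **(S2)** $[x_{ij}(a),x_{kl}(b)]=1$ if $j\ne k$ and $i\ne l$;
* **(S3)** $[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)$ if $i\ne k$.

Define $\mathrm{St}_\Phi(\Lambda)$ in the same way, with $(i,j)$ ranging over one of the sets
$$
\begin{aligned}
\Phi_0&=\{(i,j):1\le i\le6,\ 1\le j\le6,\ i\ne j\},\\
\Phi_1&=\{(i,j):1\le i\le6,\ 1\le j\le7,\ i\ne j\},\\
\Phi_2&=\{(i,j):0\le i\le6,\ 1\le j\le7,\ i\ne j\}.
\end{aligned}
$$
Thus $\mathrm{St}_{\Phi_0}=\mathrm{St}_6$. Call the indices $1,\dots,6$ *inner*. The middle index in (S3) is always inner.

**Proposition 6.** *Let $\Lambda=\mathbb Z\langle\mathcal X\rangle/(\mathcal R)$ and $\Phi\in\{\Phi_0,\Phi_1,\Phi_2\}$. Then $\mathrm{St}_\Phi(\Lambda)$ has a presentation with generators $x_{ij}(a)$, for $(i,j)\in\Phi$ and $a\in\mathcal X\cup\{1\}$, and the following relations:*

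* **(P1)** $[x_{ij}(a),x_{kl}(b)]=1$ *if $j\ne k$ and $i\ne l$;*
* **(P2)** $[x_{ij}(a),x_{jk}(1)]=[x_{ij}(1),x_{jk}(a)]=x_{ik}(a)$ *if $i\neq k$;*
* **(P3)** $x_{12}(r)=1$ *for $r\in\mathcal R$, where $x_{12}(r)$ is expanded as a word in the generators using (S1) and (S3).*

*Proof.* First work in the group defined by (P1) and (P2). By induction on $m$, we define $x_{ij}(w)$ for monomials $w$ of length at most $m$, in such a way that (S3) holds for pairs of monomials of total length at most $m$. The case $m=1$ is (P2).

Suppose this is done for $m$. We claim that (S2) holds for $x_{ij}(v)$ and $x_{kl}(w)$ whenever $|v|,|w|\le m$. Choose distinct inner indices $\mu,\nu\notin\{i,j,k,l\}$. Expand $x_{ij}(v)$ by (S3), one letter at a time, using $\mu$ and $\nu$ alternately as the middle index. This writes it in terms of generators $x_{i'j'}(a)$ with $i'\in\{i,\mu,\nu\}$ and $j'\in\{j,\mu,\nu\}$. These satisfy $j'\ne k$ and $i'\ne l$. So (P1) proves the claim when $|w|\le1$. By symmetry the claim holds when $|v|\leq1$, and the same expansion then proves it in general.

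Now let $w=abc$ have length $m+1$, where $a,c$ are nonempty monomials and $b$ may be empty. For distinct inner $j,l\notin\{i,k\}$, the claim allows us to apply (∗) to $x_{ij}(a),x_{jl}(b),x_{lk}(c)$. This gives
$$[x_{ij}(a),x_{jk}(bc)]=[x_{il}(ab),x_{lk}(c)].$$
Consider the commutators $[x_{ij}(w'),x_{jk}(w'')]$ with $w=w'w''$ and $w',w''$ nonempty. The case of empty $b$ shows that they do not depend on $j$. The general case shows that they do not depend on the factorization. Call their common value $x_{ik}(w)$. This completes the induction.

By (S2), each $x_{ij}$ extends additively to $\mathbb Z\langle\mathcal X\rangle$, and (S2) persists. So does (S3), because $x_{ik}(\cdot)$ commutes with $x_{ij}(\cdot)$ and $x_{jk}(\cdot)$, which makes the commutator biadditive. Thus (P1) and (P2) present $\mathrm{St}_\Phi(\mathbb Z\langle\mathcal X\rangle)$.

Finally impose (P3). By (S3), we get $x_{ij}(r)=1$ for all $(i,j)\in\Phi$ and $r\in\mathcal R$. By (S1) and (S3), the set of elements killed by every $x_{ij}$ is a two-sided ideal. The quotient is therefore $\mathrm{St}_\Phi(\Lambda)$. ∎

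## 5. The Steinberg group is the general linear group

Let $\pi:\mathrm{St}_n(\Lambda)\to\mathrm{GL}_n(\Lambda)$ send $x_{ij}(a)$ to the corresponding elementary matrix, and let $E_n(\Lambda)$ be its image. In the limit $n\to\infty$, the kernel of $\pi$ is $K_2(\Lambda)$ and the cokernel is $K_1(\Lambda)$.

**Theorem 7.** *Let $\Lambda$ be a nonzero $\mathbb Q$-algebra such that*

1. *$\Lambda^2\cong\Lambda$ as right modules;*
2. *for each $a\neq0$ there are $b,c$ with $bac=1$;*
3. *$K_1(\Lambda)=K_2(\Lambda)=0$.*

*Then $\pi:\mathrm{St}_6(\Lambda)\to\mathrm{GL}_6(\Lambda)$ is an isomorphism.*

We assume these hypotheses throughout the section.

**Lemma 8.** *Let $n\ge4$.*

(a) *For every $g\in\mathrm{GL}_{n-1}(\Lambda)$, we have $\mathrm{diag}(g,1)\in E_n(\Lambda)$.*

(b) *The map $\pi$ is injective on the image of $\mathrm{St}_{n-1}(\Lambda)$ in $\mathrm{St}_n(\Lambda)$.*

*Proof.* Let $N\ge n$, $I=\{1,\dots,n-1\}$ and $J=\{n,\dots,N\}$. By hypothesis 1 there are $p_\alpha,q_\alpha\in\Lambda$, for $\alpha\in J$, with $q_\alpha p_\beta=\delta_{\alpha\beta}$ and $\sum p_\alpha q_\alpha=1$. For $i,j\in I$ and $\alpha\in J$, define elements of $\mathrm{St}_n(\Lambda)$ by
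$$y_{ij}(a)=x_{ij}(a),\qquad y_{i\alpha}(a)=x_{in}(aq_\alpha),\qquad y_{\alpha i}(a)=x_{ni}(p_\alpha a).$$
These satisfy all the Steinberg relations that involve no index pair in $J\times J$. The only case that is not immediate is
$$[y_{i\alpha}(a),y_{\beta j}(b)]=x_{ij}(aq_\alpha p_\beta b)=y_{ij}(\delta_{\alpha\beta}ab)\qquad(i\ne j).$$

Let $\alpha\ne\beta$ in $J$ and $i\ne j$ in $I$. Applying (∗) to $y_{\alpha i}(a),y_{ij}(b),y_{j\beta}(c)$ gives
$$[y_{\alpha i}(a),y_{i\beta}(bc)]=[y_{\alpha j}(ab),y_{j\beta}(c)].$$
So $[y_{\alpha i}(a),y_{i\beta}(b)]$ is independent of $i$ and depends only on the product $ab$. Call it $y_{\alpha\beta}(ab)$. Now (S3) holds whenever the middle index is in $I$.

For (S2), let $k\ne\beta$ and $l\ne\alpha$, and choose $i\in I\setminus\{k,l\}$. If $(k,l)\notin J\times J$, then $y_{kl}(b)$ commutes with $y_{\alpha i}(a)$ and $y_{i\beta}(1)$, hence with $y_{\alpha\beta}(a)$. With this case established, the same argument applies to $(k,l)\in J\times J$. Relation (S1) for $y_{\alpha\beta}$ follows from (S2) and the identity $[xx',y]=x[x',y]x^{-1}[x,y]$.

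It remains to prove $[y_{k\alpha}(a),y_{\alpha l}(b)]=y_{kl}(ab)$ for $\alpha\in J$ and $k\neq l$. Choose $i\in I\setminus\{k,l\}$. If $k\in I$, apply (∗) to $y_{k\alpha}(a),y_{\alpha i}(b),y_{il}(1)$. For general $k$, use that case and apply (∗) to $y_{ki}(a),y_{i\alpha}(1),y_{\alpha l}(b)$.

We obtain a homomorphism $\kappa:\mathrm{St}_N(\Lambda)\to\mathrm{St}_n(\Lambda)$ with $\kappa(x_{kl}(a))=y_{kl}(a)$. Let $\Theta:\Lambda^N\to\Lambda^n$ be the isomorphism
$$\Theta(v)=\Bigl(v_1,\dots,v_{n-1},\sum_\alpha p_\alpha v_\alpha\Bigr).$$
Then $\pi\kappa(w)=\Theta\pi(w)\Theta^{-1}$, as one checks on the generators with an index in $I$. These generate $\mathrm{St}_N(\Lambda)$.

(a) Since $K_1(\Lambda)=0$, for some $N$ we have $\mathrm{diag}(g,1,\dots,1)=\pi(w)$ with $w\in\mathrm{St}_N(\Lambda)$. Then $\pi\kappa(w)=\mathrm{diag}(g,1)$.

(b) Suppose $w\in\mathrm{St}_{n-1}(\Lambda)$ has trivial matrix. Since $K_2(\Lambda)=0$, it becomes trivial in some $\mathrm{St}_N(\Lambda)$. Applying $\kappa$ shows that it is trivial in $\mathrm{St}_n(\Lambda)$. ∎

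By symmetry, Lemma 8 holds with any index in place of the last one.

A *frame* in $\Lambda^n$ is a finite family of vectors that is a basis of a submodule $U$ with $\Lambda^n/U\cong\Lambda$. Let $\varepsilon_1,\dots,\varepsilon_n$ be the standard basis. Since $\Lambda^k\cong\Lambda$ for all $k\geq1$, the frames indexed by a proper subset $J\subset\{1,\dots,n\}$ are exactly the families $(g\varepsilon_j)_{j\in J}$ with $g\in\mathrm{GL}_n(\Lambda)$.

**Lemma 9.** *Given finitely many frames in $\Lambda^n$, there is one vector that extends each of them to a larger frame.*

*Proof.* First, for any finite subset $S\subset\Lambda$ there is a left invertible $c$ such that each $ac$, for $a\in S$, is zero or left invertible. To see this, start with $c=1$ and treat the elements of $S$ in turn. If $ac\ne0$, choose $b,c'$ with $bacc'=1$ and replace $c$ by $cc'$. Since $c'$ is left invertible, the conditions already achieved persist.

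Let the frames span $U_1,\dots,U_m$. Choose surjections $\varphi_k:\Lambda^n\to\Lambda$ with kernel $U_k$, and vectors $v_k$ with $\varphi_k(v_k)=1$. Put $v(\lambda)=\sum_{l=1}^m\lambda^lv_l$. Choose $c$ as above for the elements $\varphi_k(v(\lambda))$ with $1\le k\le m$ and $\lambda\in\{1,\dots,m^2+1\}$.

For fixed $k$, the expression $\varphi_k(v(\lambda))c$ is a polynomial in $\lambda$ of degree at most $m$, with coefficients in the $\mathbb Q$-vector space $\Lambda$. Its coefficient of $\lambda^k$ is $c\ne0$, so it has at most $m$ rational roots. Hence for some $\lambda$ in our range, the vector $v=v(\lambda)c$ has every $a_k=\varphi_k(v)$ nonzero, and therefore left invertible.

Write $\Lambda=a_k\Lambda\oplus D_k$, so that $\Lambda\oplus D_k\cong\Lambda$. Let $p_1,p_2$ be a basis of the right module $\Lambda$. Then $a_kp_1$ freely generates a summand of $\Lambda$, with complement $a_kp_2\Lambda\oplus D_k\cong\Lambda$. Thus $vp_1$ extends every one of the frames. ∎

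Let $P_j$ be the stabilizer of $\varepsilon_j$ in $\mathrm{GL}_n(\Lambda)$. We use the standard criterion of [AH, Theorem 2.4]. Consider the nerve of the covering of a group by the left cosets of a family of subgroups. It is connected if and only if the subgroups generate the group. It is connected and simply connected if and only if the group is their free product amalgamated along their pairwise intersections.

**Lemma 10.** *For $n\ge4$, the group $\mathrm{GL}_n(\Lambda)$ equals $E_n(\Lambda)$, and it is the amalgam of $P_1,P_2,P_3$ along their pairwise intersections.*

*Proof.* For $r=2,3$, let $\Delta_r$ be the nerve for $P_1,\dots,P_r$. Identify the coset $gP_j$ with the vector $g\varepsilon_j$, marked with colour $j$. A set of vertices spans a simplex exactly when their colours are distinct and their vectors form a frame.

In $\Delta_2$, every vertex has a neighbour of the other colour. By Lemma 9, any two vertices of the same colour have a common neighbour. So $\Delta_2$ is connected, and $P_1,P_2$ generate $\mathrm{GL}_n(\Lambda)$. Each $P_j$ has the form $\Lambda^{n-1}\rtimes\mathrm{GL}_{n-1}(\Lambda)$, so it lies in $E_n(\Lambda)$ by Lemma 8(a). This proves the first assertion.

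The complex $\Delta_3$ is connected, since each vertex of colour $3$ has a neighbour in $\Delta_2$. The link of a vertex $v$ of colour $3$ is also connected, by the argument for $\Delta_2$ applied to frames containing $v$.

Consider an edge loop in $\Delta_3$. Each passage through a vertex of colour $3$ can be replaced, up to homotopy, by a path in the link of that vertex. The resulting loop lies in $\Delta_2$. By Lemma 9, a single vertex of colour $3$ spans a triangle with each of its edges, so the loop is null-homotopic. Thus $\Delta_3$ is simply connected. ∎

*Proof of Theorem 7.* Take $n=6$. Surjectivity is part of Lemma 10.

For $J\subset\{1,2,3\}$ with $|J|\in\{1,2\}$, put $P_J=\bigcap_{j\in J}P_j$. Let $\widetilde P_J\le\mathrm{St}_6(\Lambda)$ be generated by the $x_{ik}(a)$ with $k\notin J$. After reordering coordinates, $P_J$ consists of the block matrices
$$\begin{pmatrix}1&*\\0&g\end{pmatrix},\qquad g\in\mathrm{GL}_{6-|J|}(\Lambda).$$
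Lemma 10 in ranks $4$ and $5$ shows that $\pi(\widetilde P_J)=P_J$.

For a single index $j$ we have $\widetilde P_j=US$. Here $U$ is the abelian group generated by the $x_{jk}(a)$, and $S$ is generated by the $x_{ik}(a)$ with $i,k\ne j$ and normalizes $U$. The map $\pi$ is clearly injective on $U$, and it is injective on $S$ by Lemma 8(b). Also $\pi(U)\cap\pi(S)=1$. Hence $\pi:\widetilde P_j\to P_j$ is an isomorphism. Let $\rho_j$ be its inverse.

The maps $\rho_i$ and $\rho_j$ agree on $P_i\cap P_j=\pi(\widetilde P_{\{i,j\}})$, because $\widetilde P_{\{i,j\}}\subset\widetilde P_i\cap\widetilde P_j$. By Lemma 10 they extend to a homomorphism $\rho:\mathrm{GL}_6(\Lambda)\to\mathrm{St}_6(\Lambda)$. Every Steinberg generator lies in some $\widetilde P_j$, so $\rho\pi$ is the identity. Thus $\pi$ is injective. ∎

## 6. Proofs of the main theorems

By (6), Lemmas 1 and 2, and Proposition 5, the ring $A$ satisfies the hypotheses of Theorem 7. Therefore
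$$\mathrm{St}_6(A)\cong\mathrm{GL}_6(A)\cong G. \tag{7}$$

### The presentations

**Theorem 11.** *Let $\mathcal X$ be the ten generators of $A$, and let $\mathcal R$ be its 37 relators. Take the generators and relations (P1)–(P3) of Proposition 6.*

1. *For $\Phi_0$, they present $G$.*
2. *For $\Phi_1$, together with $x_{17}(s_0)=x_{17}(\sigma_0)=x_{17}(1)$, they present $M\rtimes G$.*
3. *For $\Phi_2$, together with $x_{17}(s_0)=x_{17}(\sigma_0)=x_{17}(1)$ and $x_{01}(t_0)=x_{01}(\tau_0)=x_{01}(1)$, they present $\Gamma$.*

All these relations are short. For example, the relation $h=1+s_1ht_1$ contributes
$$x_{12}(h)=x_{12}(1)\,[x_{13}(s_1),[x_{34}(h),x_{42}(t_1)]].$$

*Proof.* Part 1 follows from (7) and Proposition 6.

For part 3, let $\widetilde\Gamma$ be the presented group. By Proposition 6 it is the quotient of $\mathrm{St}_{\Phi_2}(A)$ by the four extra relations. Using (6), regard $\Gamma$ as a group of block matrices on $\mathbb Q\oplus M^6\oplus\mathbb Q$, with the summands numbered $0,\dots,7$.

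Let $\iota_j$ be the identity of $M$ for inner $j$, and let $\iota_0=\iota_7:\mathbb Q\to M$ be the inclusion of the constants. Its adjoint takes the constant term. Send $x_{ij}(a)$ to the identity matrix plus the block $\iota_i^*a\iota_j$ in position $(i,j)$.

The Steinberg relations hold, because the middle index in (S3) is inner. The extra relations hold, because $s_0\mathbf 1=\sigma_0\mathbf 1=\mathbf 1$. We obtain a homomorphism $\widetilde\Gamma\to\Gamma$. It is surjective by (7) and the equality $A\mathbf 1=M$.

In $\widetilde\Gamma$, for $r\in\{s_0-1,\sigma_0-1\}$, $b\in A$ and $i\ne1$, we have
$$x_{i7}(br)=[x_{i1}(b),x_{17}(r)]=1.$$
Then also $x_{17}(br)=[x_{12}(b),x_{27}(r)]=1$. So every $x_{i7}$ kills $\mathfrak a$. Symmetrically, every $x_{0j}$ kills $\mathfrak a^*$. In particular, $x_{07}$ kills $\mathfrak a+\mathfrak a^*$.

By the Steinberg relations, each element of $\widetilde\Gamma$ can be written as
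$$x_{07}(c)\prod_{i=1}^6x_{i7}(a_i)\prod_{j=1}^6x_{0j}(b_j)\cdot w,$$
with $w$ in the image of $\mathrm{St}_6(A)$. Suppose that it maps to the identity. The middle block gives $w=1$, by (7). The last column and first row give $a_i\mathbf 1=0$ and $b_j^*\mathbf 1=0$. By Lemma 3, $a_i\in\mathfrak a$ and $b_j\in\mathfrak a^*$, so both products are trivial. Finally $\langle\mathbf 1,c\mathbf 1\rangle=0$, so $c\in\mathfrak a+\mathfrak a^*$ and $x_{07}(c)=1$. This proves part 3.

Omitting the index $0$ from this argument proves part 2. ∎

### Proof of Theorem A

Finite presentability is Theorem 11(1).

A central element of $\mathrm{GL}_6(A)$ commutes with all elementary matrices, so it is a scalar matrix whose entry $z$ is central in $A$. The polynomial $z\mathbf 1$ is fixed by $s_0$ and $\sigma_0$, so it is a constant $\lambda$. Since $M=A\mathbf 1$ is faithful, $z=\lambda$. Thus the centre of $G$ is $\mathbb Q^\times$.

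**(1)** Write $\overline{\mathbb Q}$ as the union of number fields $\mathbb Q=F_0\subset F_1\subset\cdots$, and put $d_i=[F_i:F_{i-1}]$. The regular representation embeds $F_i$ in $F_{i-1}\otimes_{\mathbb Q}\mathrm{Mat}_{d_i}(\mathbb Q)$, and restricts to $a\mapsto a\otimes1$ on $F_{i-1}$. Hence $\overline{\mathbb Q}$ embeds in $\bigotimes_{i\geq1}\mathrm{Mat}_{d_i}(\mathbb Q)$.

Iterating the isomorphism $A\cong\mathrm{Mat}_d(\mathbb Q)\otimes_{\mathbb Q}A$ of (6) embeds this infinite tensor product unitally in $A$. So $\mathrm{GL}_\infty(\overline{\mathbb Q})\le\mathrm{GL}_\infty(A)$. With $p_i=s_1^{i-1}s_0$ for all $i\geq1$, the map
$$g\mapsto1+\sum_{i,j}p_i(g_{ij}-\delta_{ij})p_j^*$$
embeds $\mathrm{GL}_\infty(A)$ in $G$.

Every countable abelian group embeds in $\bigoplus_{\mathbb N}(\mathbb Q\oplus\mathbb Q/\mathbb Z)$. This group embeds block-diagonally in $\mathrm{GL}_\infty(\overline{\mathbb Q})$, using unipotent matrices and roots of unity.

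**(2)** Let $\zeta\in A^\times$ be the image under (6) of the permutation matrix of an $n$-cycle. Then $\zeta^n=1$, and $\zeta^k\in\mathbb Q$ only if $n$ divides $k$. For each homomorphism $\chi:\mathbb Q^\times\to\mathbb Z/n$, define a homomorphism
$$\theta_\chi:\mathrm{GL}_n(\mathbb Q)\to\mathrm{GL}_n(A)\cong G,\qquad g\mapsto\zeta^{\chi(\det g)}g .$$
It fixes the scalar matrices, so its image contains the centre.

If $\theta_\chi(g)=\theta_{\chi'}(g')$, then $\zeta^{\chi(\det g)-\chi'(\det g')}$ is rational. Hence $g=g'$ and $\chi(\det g)=\chi'(\det g)$. So each $\theta_\chi$ is injective, and distinct $\chi$ give distinct images. There are continuum many $\chi$, since their values at the primes are arbitrary.

**(3)** Let $\mathbb Q[z^{\pm1}]\otimes L_{\mathbb Q}$ act on the vector space with basis the set $\mathbb R=\mathbb Z\times[0,1)$, as follows. The element $z$ acts by $x\mapsto x+1$. The element $\sigma_i$ sends $n+\omega$ to $n+(i+\omega)/2$, for $n\in\mathbb Z$ and $\omega\in[0,1)$. The element $\tau_i$ inverts $\sigma_i$ on its image and kills the other basis vectors.

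The Leavitt algebra $L_{\mathbb Q}$ is simple, by the proof of Lemma 2 with the Latin generators omitted. So this module is a tensor product over $\mathbb Q$ of faithful modules, and is faithful.

An element of $\overline T$ commutes with $x\mapsto x+1$. It maps each interval of some standard dyadic partition of $[0,1)$ affinely onto an integer translate of a standard dyadic interval. It therefore acts as a finite sum $\sum_k z^{n_k}\sigma_{v_k}\tau_{w_k}$. Thus $\overline T\le(\mathbb Q[z^{\pm1}]\otimes L_{\mathbb Q})^\times$. Since $h$ has infinitely many eigenvalues, $z\mapsto h$ embeds this ring in $R\otimes_{\mathbb Q}L_{\mathbb Q}=A$. ∎

### Proof of Theorem B

Finite presentability is Theorem 11(3), and $G$ is the block-diagonal subgroup of $\Gamma$.

Let a central element have entries $g,v,\xi,q$. Commuting it with the unitriangular matrices whose only off-diagonal entry is $v'\in M$ gives $gv'=v'$ and $\xi(v')=0$. So $g=1$ and $\xi=0$. Commuting it with those whose only off-diagonal entry is $\xi'\in M^\vee$ gives $\xi'(v)=0$, so $v=0$. The remaining matrices are central and form a copy of $(\mathbb Q,+)$. ∎

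By (3), the central element $1/n$ is $x_{07}(t_0t_1^{n-1}h^{-1}s_1^{n-1}s_0)$, an explicit iterated commutator of the generators.

### Proof of Theorem C

The group $H=M\rtimes G$ is finitely presented by Theorem 11(2), and it acts faithfully on $M$ by Lemma 2.

Identify $M$ with $M^6$. If one coordinate of a vector is nonzero, then by simplicity of $M$ elementary matrices can change the other five coordinates arbitrarily. Repeating this moves the vector to $(\mathbf 1,0,\dots,0)$. So $G$ is transitive on nonzero vectors, and $H$ is $2$-transitive. Its point stabilizers are conjugate to $G$, hence finitely generated.

Belk and Zaremsky [BZ] associate to a faithful action of $H$ on a countable set a simple group containing $H$, the twisted Brin–Thompson group. Here it consists of the homeomorphisms of $(\{0,1\}^{\mathbb N})^M$ given locally by prefix replacements in finitely many coordinates and a permutation of the coordinates by an element of $H$.

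By [Za, Theorem A], this group is finitely presented provided that $H$ is finitely presented, the point stabilizers are finitely generated, and there are finitely many orbits of two-element subsets. We have verified all three conditions. The group contains $\mathrm{GL}_\infty(\overline{\mathbb Q})$ by Theorem A. ∎
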